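\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\rk}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pure C$^*$-Algebras are $K$-Stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every pure C$^*$-algebra is $K$-stable, which answers a question of Thiel recorded as Problem LVIII by Schafhauser, Tikuisis and White. The proof shows that pureness passes to locally trivial bundles over arbitrary compact Hausdorff spaces, and deduces that certain Stiefel spaces are contractible. No assumption is made on ideals, units or quasitraces.
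\end{abstract}
\maketitle

\section{Introduction}

Pure C$^*$-algebras were introduced by Winter in \cite{Wi12}. They are the C$^*$-algebras whose Cuntz semigroup is almost unperforated and almost divisible; these two conditions play the role of the comparison and divisibility of projections in a II$_1$ factor. All $\mathcal Z$-stable and all purely infinite C$^*$-algebras are pure, and for simple, separable, nuclear C$^*$-algebras pureness is equivalent to $\mathcal Z$-stability \cite{EHSSTW}. In general, however, pureness does not provide any central sequences.

A C$^*$-algebra $A$ is \emph{$K$-stable}, in the sense of Thomsen \cite{Th91}, if the inclusions of unitary groups $U(M_n(A))\to U(M_{n+1}(A))$ induce isomorphisms on all homotopy groups. In particular, $U(A)/U_0(A)\to K_1(A)$ is then a bijection. This was shown for $\mathcal Z$-stable C$^*$-algebras by Jiang \cite{Ji97} and for simple, purely infinite C$^*$-algebras by Zhang \cite{Zh01}. Thiel asked whether it holds for all pure C$^*$-algebras; see \cite[Problem LVIII]{STW}. Lin's theorem \cite{Li25} gives the statement about $K_1$ in the simple case. The closest result to ours is due to Evington, Hua, Schafhauser, Seth, Tikuisis and White \cite{EHSSTW}. They prove $K$-stability for unital, simple, pure C$^*$-algebras whose quasitraces are traces and, more generally, for unital C$^*$-algebras that have strict comparison with respect to bounded traces and an almost divisible unit. Their method uses the trace-kernel extension, and so depends on traces.

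Our main result (Theorem~\ref{thm:main}) answers Thiel's question in full: every pure C$^*$-algebra is $K$-stable. In fact, the inclusions above are homotopy equivalences. We also show that full projections over a pure C$^*$-algebra are determined by their $K_0$-class (Corollary~\ref{cor:cancel}).

A large part of the work concerns a second question, namely whether $C(X,A)$ is pure when $A$ is. Seth and Vilalta \cite{SV26} proved this when $A$ is simple, and when all quotients of $A$ are stably finite. We prove it for all pure $A$. More generally, a $C(X)$-algebra with pure fibres is pure if $X$ is metrisable and finite dimensional, or if the algebra is locally trivial (Theorems~\ref{thm:findim} and~\ref{thm:loctriv}). These hypotheses cannot simply be dropped, as we recall in Section~\ref{sec:example}.

The last step of our argument parallels the proof by Evington and Pennig \cite{EP16} that locally trivial W$^*$-bundles with fibre the hyperfinite II$_1$ factor $\mathcal R$ are trivial. They view an algebra as the sections of a bundle, pass to a principal bundle, and trivialise the latter by a contractibility theorem, so that the dimension of the base plays no role. Their contractible space is $\mathrm{Aut}(\mathcal R)$, supplied by \cite{PT93}. Ours is a Stiefel space of isometries, which is the base of a principal bundle with total space $U(M_{n+1}(A))$ and structure group $U(M_n(A))$. Its contractibility has to be proved. A map from $X$ to the Stiefel space of $A$ is a single point of the Stiefel space of $C(X,A)$, so it suffices to know that $C(X,A)$ is pure and that Stiefel spaces of pure C$^*$-algebras are connected. Both facts come from one transitivity statement (Proposition~\ref{prop:move}): two copies of a positive element, each accompanied by twenty further orthogonal copies, can be moved approximately onto each other by a path of unitaries.

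Several ingredients are familiar. Moving one element to another by rotating through orthogonal copies is classical; see \cite{Cu81,BRR08}. The use of Stiefel spaces in non-stable $K$-theory goes back at least to \cite{Ri87,Th91}, and shrinking the support of an operator is the idea behind the contractions in \cite{DD63,PT93}. Lemma~\ref{lem:GP} is a quantitative relative of the matrix diagonalisation property of strongly purely infinite C$^*$-algebras \cite{KR02} and of Kirchberg's squeezing property, which he used to study the purely infinite case of the problem \cite{Ki}. We rely on the permanence and dimension reduction results of \cite{APTV,PTV}, which are stated in Theorem~\ref{thm:known}.

Section~2 fixes notation and proves the transitivity statement. In Section~3, we use it to glue local sections and show that bundles of pure C$^*$-algebras are pure. In Section~4, we contract the Stiefel space and prove the main theorem. Section~5 discusses the hypotheses.

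\section{Pure C$^*$-Algebras, Frames and General Position}

This section collects the facts about Cuntz comparison that we need, and then shows that positive elements of a pure C$^*$-algebra can be put in general position.

For a C$^*$-algebra $A$, let $U(A)$ be the group of unitary multipliers $u$ with $u-1\in A$, in the norm topology, and let $U_0(A)$ be its identity component. If $B\subseteq A$ is a subalgebra, we regard $U(B)$ as a subgroup of $U(A)$ in the obvious way. For $a\in A_+$, we write $\her(a)=\overline{aAa}$, we write $[a]$ for the class of $a$ in the Cuntz semigroup $\Cu(A)$, and we set
\[
\rk{a}=[(a-\tfrac12)_+].
\]
Let $g_\eps\colon[0,\infty)\to[0,1]$ be the continuous function that is $0$ on $[0,\eps/2]$, is $1$ on $[\eps,\infty)$ and is linear in between.

\begin{dfn}
Let $a\in A_+$ and let $B\subseteq A$ be a hereditary subalgebra. An \emph{$n$-frame for $a$ in $B$} is a tuple $(x_0,\dots,x_{n-1})$ in $A$ such that $x_i^*x_j=\delta_{ij}a$ and $x_ix_i^*\in B$ for all $i,j$.
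\end{dfn}

Recall that $[y^*y]=[yy^*]$, that $[a]\le[b]$ if $a\in\her(b)$, and that $[a+b]\le[a]+[b]$, with equality if $ab=0$. Moreover, $[a]=\sup_{\eps>0}[(a-\eps)_+]$ and $[(a-\eps)_+]\ll[a]$, and addition respects $\ll$ and suprema of increasing sequences. We shall use the following standard facts for $a,b\in A_+$; see \cite{Ro92,CEI08} and \cite[Section 1]{Ph14}.
\begin{itemize}
\item[(C1)] If $\|a-b\|<\eps$ or $a\le b+\eps1$, then $[(a-\eps)_+]\le[b]$.
\item[(C2)] If $n[a]\le[b]$ and $f\ge0$ is continuous and vanishes near $0$, then $f(a)$ has an $n$-frame in $\her(b)$.
\item[(C3)] If $a\le b$, then $\rk a\le\rk b$. In general, $[(a+b-\frac34)_+]\le\rk a+[(b-\frac14)_+]$.
\item[(C4)] If $x\ll n[b]+y$ in $\Cu(A)$, then $x\le n\rk{g_\eps(b)}+y$ for all small $\eps>0$.
\end{itemize}

\begin{dfn}
For $x,y\in\Cu(A)$, write $x<_sy$ if $(k+1)x\le ky$ for some $k\geq1$. We say that $A$ has \emph{$m$-comparison} if $x<_sy_j$ for $j=0,\dots,m$ implies $x\le y_0+\dots+y_m$. We say that $A$ is \emph{$n$-almost divisible} if, whenever $x'\ll x$ and $k\ge1$, there is $y$ with $ky\le x$ and $x'\le(k+1)(n+1)y$. These properties are called \emph{almost unperforation} and \emph{almost divisibility} when $m=0$ and $n=0$, respectively, and $A$ is \emph{pure} if both of these hold.
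\end{dfn}

\begin{thm}\label{thm:known}
\begin{itemize}
\item[(a)] \cite{PTV} Pureness passes to stabilisations, hereditary subalgebras, quotients, extensions and inductive limits.
\item[(b)] \cite{APTV} A C$^*$-algebra that has $m$-comparison and is $n$-almost divisible, for some $m$ and $n$, is pure.
\end{itemize}
\end{thm}

We measure the failure of orthogonality of $a,b\in A_+$ by
\[
\omega(a,b)=\|a^{1/2}ba^{1/2}\|.
\]
Since $\omega(yy^*,zz^*)=\|y^*z\|^2$, this quantity is symmetric. It is therefore monotone, subadditive and positively homogeneous in each variable. The next lemma explains why almost orthogonal elements are useful.

\begin{lem}\label{lem:rotate}
Let $e,v,w\in A$ be contractions with $v^*ve=w^*we=e$. Then there is $u\in U_0(A)$ with $\|uve-we\|\le\pi\|v^*w\|$.
\end{lem}
\begin{proof}
Set $k=wv^*-vw^*$ and $\xi(t)=(\cos t)\,ve+(\sin t)\,we$. Then
\[
\xi'(t)-k\xi(t)=(\cos t)\,vw^*ve-(\sin t)\,wv^*we
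\]
has norm at most $2\|v^*w\|$. As $k^*=-k$, the same bound holds for the derivative of $\exp(-tk)\xi(t)$. Integrate over $[0,\pi/2]$ and take $u=\exp(\pi k/2)$.
\end{proof}

We now put a projection and a positive element in general position. Each of them is split into a part that is already almost orthogonal to the other and a remainder. The remainder is then shared between the two.

\begin{lem}\label{lem:GP}
Let $A$ be almost divisible, $q\in A$ a projection, $b\in A_+$, $x\ll[b]$ and $0<\delta<1$. Then there are positive elements $c\in\her(b)$ and $d\in qAq$ of norm at most $2$ such that
\[
\omega(c,d)\le\delta,\qquad x\le4\rk c,\qquad [q]\le2\rk d .
\]
\end{lem}
\begin{proof}
Set $\eta=\delta/3$. Choose $p=g_\eps(b)$ with $x\le[(p^2-\frac34)_+]$, and let
\[
T=pqp,\qquad l=p(1-g_\eta(T))p,\qquad h=p\,g_\eta(T)\,p.
\]
Then $\omega(l,q)=\|(1-g_\eta(T))T\|\le\eta$. Since $p^2=l+h$, (C3) gives
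\begin{equation}\label{eq:GP1}
x\le\rk l+[(h-\tfrac14)_+].
\end{equation}
We have $[h]\le[g_\eta(T)]$. By almost divisibility, there is $a\in(A\otimes\K)_+$ with $2[a]\le[g_\eta(T)]$ and $[(h-\frac18)_+]\le3[a]$. Applying (C2) to a suitable cut-down of $a$, we obtain positive elements $h_1,h_2\in\her(g_\eta(T))$ with
\[
h_1h_2=0,\qquad[h_1]=[h_2],\qquad[(h-\tfrac14)_+]\ll3[h_1].
\]
Let $\theta(t)=1/\max(t,\eta/2)$, so that $T\theta(T)h_i=h_i$. Define
\[
y=qp\,\theta(T)h_2^{1/2},\qquad k_1=ph_1p\in\her(b),\qquad k_2=yy^*\in qAq.
\]
Then $k_1y=ph_1T\theta(T)h_2^{1/2}=0$, so $k_1k_2=0$. Moreover,
\[
\tfrac\eta2h_1\le h_1^{1/2}Th_1^{1/2}\le h_1^{1/2}p^2h_1^{1/2}\le h_1,
\qquad
h_2\le h_2^{1/2}\theta(T)h_2^{1/2}=y^*y\le\tfrac2\eta h_2.
\]
Hence $[k_1]=[h_1]=[h_2]=[k_2]$.

By (C4), there is a positive contraction $m_1\in C^*(k_1)$ with $[(h-\frac14)_+]\le3\rk{m_1}$. Set $c=l+m_1$. Then $x\le4\rk c$ by \eqref{eq:GP1} and (C3).

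Next, let $h'=g_\eta(qm_1q)$ and $l'=q-h'$. Then $\omega(l',m_1)\le\eta$ and $[h']\le[m_1]\le[k_2]$. Choose a positive contraction $m_2\in C^*(k_2)$ with $[(h'-\frac14)_+]\le\rk{m_2}$, and set $d=l'+m_2$. Then
\[
[q]=[(q-\tfrac34)_+]\le\rk{l'}+\rk{m_2}\le2\rk d.
\]
Finally, $d\le2q$ and $m_1m_2=0$, so $\omega(c,d)\le2\omega(l,q)+\omega(m_1,l')\le3\eta$.
\end{proof}

Lemma~\ref{lem:GP} needs a projection, and we shall only find one in a quotient. The following lemma is used to lift its conclusion.

\begin{lem}\label{lem:lift}
Let $\pi\colon A\to A/I$ be a quotient map. Suppose that $b,c\in A_+$ satisfy $[\pi(b)]\le n[\pi(c)]$, and let $x\ll[b]$. Then there is a positive contraction $j\in I$ with $x\le n[c]+\rk j$.
\end{lem}
\begin{proof}
Choose $\eps>0$ with $x\ll[(b-\eps)_+]$. There are $y_1,\dots,y_n\in A$ and a self-adjoint $j_0\in I$ with $\|b-\sum_iy_i^*cy_i-j_0\|<\eps$. Then $b\le\sum_iy_i^*cy_i+|j_0|+\eps1$, so $x\ll n[c]+[\,|j_0|\,]$ by (C1). Now apply (C4).
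\end{proof}

We can now prove the transitivity statement on which the rest of the paper is based.

\begin{prop}\label{prop:move}
Let $A$ be pure, $B\subseteq A$ a hereditary subalgebra and $a\in A_+$. Let $(x_0,\dots,x_{20})$ and $(y_0,\dots,y_{20})$ be $21$-frames for $a$ in $B$. Then, for every $\eta>0$, there is $u\in U_0(B)$ with $\|ux_0-y_0\|<\eta$.
\end{prop}
\begin{proof}
Write $x_i=v_ia^{1/2}$ and $y_i=w_ia^{1/2}$ for the polar decompositions in $A^{**}$. Replacing $x_i$, $y_i$ and $a$ by $x_iv_0^*$, $y_iv_0^*$ and $x_0x_0^*$, we may assume that all these elements lie in $B$. We may also assume that $\|a\|\le1$. From now on, we work in the pure C$^*$-algebra $B$. Note that $v_if(a),w_if(a)\in B$ whenever $f$ is continuous and $f(0)=0$.

Fix $0<\delta<1$, and let $e_k=g_{\delta/2^{k-1}}(a)$ for $k=1,\dots,5$. Then $e_{k+1}e_k=e_k$ and $[e_1]\ll\dots\ll[e_5]\ll[a]$. Set
\[
v=v_0e_2,\qquad w=w_0e_2,\qquad b_k=\sum_{i=1}^6w_ie_kw_i^*,\qquad S=v_0e_5v_0^*+b_5.
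\]
We use the three hereditary subalgebras
\[
B_1=\her\Big(\sum_{i=1}^{20}x_ix_i^*\Big),\qquad B_2=\her(b_4),\qquad Z=\overline{(1-g_\delta(S))B(1-g_\delta(S))}.
\]
We have $B_1v=0$ and $B_2w=0$. Moreover, $vv^*\le S$, and every positive contraction in $B_2$ is dominated by $b_5\le S$. Every positive contraction $z\in Z$ satisfies
\begin{equation}\label{eq:Z}
\omega(z,S)\le\delta.
\end{equation}
Our aim is to construct $s_1,s_2\in B_+$ with
\begin{equation}\label{eq:aim}
[e_2]\le\rk{s_1},\quad[e_2]\le\rk{s_2},\quad\omega(vv^*,s_1)\le2\delta,\quad\omega(s_1,s_2)\le8\delta,\quad s_2w=0.
\end{equation}

\emph{Step 1: a quotient.} Let $I$ be the closed ideal generated by $Z$, and let $\pi\colon B\to B/I$ be the quotient map. Then $g_\delta(\pi(S))$ is a unit for $B/I$, which we allow to be zero. Hence
\[
[1]\le[\pi(S)]\le7[\pi(a)]\le20[\pi(a)].
\]
By (C2), $\pi(B_1)$ contains a projection $q$ equivalent to $1$. Apply Lemma~\ref{lem:GP} in $B/I$ to $q$ and $[\pi(b_3)]\ll[\pi(b_4)]$, and lift the resulting elements. This gives positive elements $c\in B_2$ and $d\in B_1$ of norm at most $2$ with
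\begin{equation}\label{eq:quot}
\omega(\pi(c),\pi(d))\le\delta,\qquad[\pi(b_3)]\le4\rk{\pi(c)},\qquad[1]\le2\rk{\pi(d)}.
\end{equation}

\emph{Step 2: the element $s_2$.} The second inequality in \eqref{eq:quot} also holds in the hereditary subalgebra $\pi(B_2)$ of $B/I$. Lemma~\ref{lem:lift}, applied in $B_2$ with $x=[b_2]$, gives a positive contraction $j\in B_2\cap I$ such that $[b_2]\le4\rk c+\rk j$. Set $s_2=c+j$. Then $6[e_2]=[b_2]\le5\rk{s_2}$, so $[e_2]\le\rk{s_2}$ by almost unperforation. We also have $s_2w=0$ and $s_2\le3S$.

\emph{Step 3: the element $s_1$.} Since $\pi(s_2)=\pi(c)$, we have $\|\pi(s_2^{1/2}d^{1/2})\|^2\le\delta$. Using an approximate unit of $I$, choose a positive contraction $h\in I$ with $\|s_2^{1/2}d^{1/2}(1-h)\|^2\le2\delta$. Then $d'=d^{1/2}(1-h)^2d^{1/2}$ lies in $B_1$ and satisfies
\[
\pi(d')=\pi(d),\qquad\omega(d',s_2)\le2\delta.
\]
Put $\kappa=7[e_5]$, so that $[S]\le\kappa\ll7[a]$. By \eqref{eq:quot}, the element $(d'-\frac12)_+$ together with $Z$ generates $B$ as a closed ideal. Hence there are $M\ge1$ and a positive contraction $z_1\in Z$ with
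\begin{equation}\label{eq:full}
\kappa\le M\rk{d'}+M\rk{z_1}.
\end{equation}
Next, let $F=\sum_{i=0}^{20}x_ix_i^*$ and $\varphi=1-g_\delta(S)$. From $F=F^{1/2}\varphi F^{1/2}+F^{1/2}g_\delta(S)F^{1/2}$, we get
\[
3\kappa\ll21[a]=[F]\le[\varphi^{1/2}F\varphi^{1/2}]+\kappa.
\]
As $\varphi^{1/2}F\varphi^{1/2}\in Z$, (C4) gives a positive contraction $z_2\in Z$ with
\begin{equation}\label{eq:rank}
3\kappa\le\rk{z_2}+\kappa.
\end{equation}
Set $s_1=d'+z_1+z_2$ and $\sigma=\rk{s_1}$. By \eqref{eq:full}, \eqref{eq:rank} and (C3), we have $\kappa\le2M\sigma$ and $3\kappa\le\sigma+\kappa$. By induction, $(2n+1)\kappa\le n\sigma+\kappa$ for all $n$. For $n=2M$, this gives $(2n+1)\kappa\le2n\sigma$. Therefore $[e_2]\le\kappa\le\sigma$. Finally, \eqref{eq:Z} yields
\[
\omega(vv^*,s_1)\le0+\delta+\delta,\qquad\omega(s_1,s_2)\le2\delta+3\delta+3\delta.
\]
This proves \eqref{eq:aim}.

\emph{Step 4: three rotations.} By \eqref{eq:aim} and (C2), there are $t_1,t_2\in B$ with $t_i^*t_i=g_1(e_2)$ and $t_it_i^*\in\her((s_i-\frac12)_+)$. These are contractions, so $t_it_i^*\le2s_i$. It follows that
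\[
\|v^*t_1\|^2\le4\delta,\qquad\|t_1^*t_2\|^2\le32\delta,\qquad t_2^*w=0.
\]
Each $y\in\{v,t_1,t_2,w\}$ satisfies $y^*ye_1=e_1$. Three applications of Lemma~\ref{lem:rotate} give $u\in U_0(B)$ with $\|uve_1-we_1\|\le8\pi\sqrt\delta$. Now $x_0e_1=ve_1a^{1/2}$, $y_0e_1=we_1a^{1/2}$ and $\|a^{1/2}(1-e_1)\|\le\sqrt\delta$. Thus $\|ux_0-y_0\|\le(8\pi+2)\sqrt\delta$, which is less than $\eta$ for small $\delta$.
\end{proof}

\section{Bundles of Pure C$^*$-Algebras}

In this section we treat frames as local sections of a bundle, and use Proposition~\ref{prop:move} to glue them together.

Let $X$ be a compact Hausdorff space. A \emph{$C(X)$-algebra} is a C$^*$-algebra $A$ with a unital $*$-homomorphism from $C(X)$ to the centre of its multiplier algebra. For closed $Y\subseteq X$, the restriction $A_Y$ is the quotient by $C_0(X\setminus Y)A$. The fibre at $x$ is $A_x=A_{\{x\}}$, and $a(x)$ denotes the image of $a$ in $A_x$. The function $x\mapsto\|a(x)\|$ is upper semicontinuous, and its supremum over $Y$ is the norm of $a$ in $A_Y$; see, for example, \cite{HRW07}. Together with (C1), this has the following consequence.
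\begin{itemize}
\item[(C5)] If $n[a(x)]\le m[b(x)]$ and $\eps>0$, then $n[(a-\eps)_+]\le m[b]$ holds in $\Cu(A_Y)$ for some closed neighbourhood $Y$ of $x$.
\end{itemize}

We begin with the interval.

\begin{prop}\label{prop:glue}
Let $A$ be a $C([0,1])$-algebra with pure fibres, and let $a,b\in(A\otimes\K)_+$. If $21[a(t)]\le[b(t)]$ for all $t\in[0,1]$, then $[a]\le[b]$.
\end{prop}
\begin{proof}
We may assume that $A$ is stable, that $a,b\in A$, and that $\|a\|\le1$. Fix $\eps>0$, set $e=(a-\eps)_+$, and choose $\eta>0$ with $\eta(2+\eta)<\eps$.

By (C5) and (C2), each point has a closed neighbourhood $Y$ such that $e$ has a $21$-frame in $\her(b)$ in the restriction $A_Y$. Its entries lift to the closed right ideal $\overline{bA}$. By compactness, there are $0=t_0<\dots<t_n=1$ and tuples $(x_0^k,\dots,x_{20}^k)$ in $\overline{bA}$, for $k=1,\dots,n$, such that $(x_i^k(t))_i$ is a frame for $e(t)$ in $\her(b(t))$ for all $t$ in a neighbourhood of $[t_{k-1},t_k]$.

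For $k<n$, Proposition~\ref{prop:move} gives a unitary in $U_0(\her(b(t_k)))$ that moves $x_0^k(t_k)$ to within distance less than $\eta$ of $x_0^{k+1}(t_k)$. Write this unitary as a product of exponentials. Lift the exponents to skew-adjoint elements of $\her(b)$, and multiply them by a real-valued continuous function that is $0$ at $t_{k-1}$ and $1$ at $t_k$. We obtain $u_k\in U(\her(b))$ with $u_k(t_{k-1})=1$ that lifts the given unitary at $t_k$. Put $u_n=1$ and $r_k=u_kx_0^k\in\overline{bA}$. Then $r_k(t)^*r_k(t)=e(t)$ on a neighbourhood of $[t_{k-1},t_k]$, and
\[
\|r_k(t)-r_{k+1}(t)\|<\eta
\]
at $t=t_k$, hence also on a neighbourhood of $t_k$.

Choose a partition of unity $(\chi_k)_{k=1}^n$ that passes from $\chi_k=1$ to $\chi_{k+1}=1$ within a sufficiently small neighbourhood of $t_k$, and let $r=\sum_k\chi_kr_k\in\overline{bA}$. For every $t$, there is $k$ with $\|r(t)-r_k(t)\|<\eta$ and $r_k(t)^*r_k(t)=e(t)$. Therefore $\|r^*r-e\|\le\eta(2+\eta)<\eps$. By (C1),
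\[
[(a-2\eps)_+]\le[r^*r]=[rr^*]\le[b].
\]
As $\eps$ was arbitrary, $[a]\le[b]$.
\end{proof}

\begin{prop}\label{prop:interval}
A $C([0,1])$-algebra $A$ with pure fibres is pure.
\end{prop}
\begin{proof}
We may assume that $A$ is stable. We verify the hypotheses of Theorem~\ref{thm:known}(b).

Suppose that $[a]<_s[b_j]$ for $j=0,\dots,20$. The fibres are almost unperforated, so $[a(t)]\le[b_j(t)]$ for all $t$ and $j$. Proposition~\ref{prop:glue} gives $[a]\le\sum_j[b_j]$. Thus $A$ has $20$-comparison.

Now fix $a\in A_+$, $\eps>0$ and $k\ge1$, and put $K=63k$. Let $t_0\in[0,1]$. By almost divisibility of the fibre, there is $c_0\in A_+$ with $K[c_0(t_0)]\le[a(t_0)]$ and $[(a(t_0)-\eps/4)_+]\le(K+1)[c_0(t_0)]$. Choose $\delta>0$ such that $c_1=(c_0-\delta)_+$ satisfies $[(a(t_0)-\eps/2)_+]\le(K+1)[c_1(t_0)]$. By (C5),
\begin{equation}\label{eq:local}
K[c_1(t)]\le[a(t)],\qquad[(a(t)-\eps)_+]\le(K+1)[c_1(t)]
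\end{equation}
for all $t$ near $t_0$.

We can therefore cover $[0,1]$ by relatively open intervals $J_1,\dots,J_m$, with each point lying in at most two of them, such that the inequalities \eqref{eq:local} hold on $J_i$ for some element $c_i\in A_+$. Choose continuous $f_i\ge0$ that are non-zero exactly on $J_i$, and let $c=\bigoplus_if_ic_i$. For all $t$,
\[
63k[c(t)]\le2[a(t)],\qquad[(a(t)-\eps)_+]\le(K+1)[c(t)].
\]
The first inequality implies $21k[c(t)]\le[a(t)]$ by almost unperforation. Applying Proposition~\ref{prop:glue} twice, we get
\[
k[c]\le[a],\qquad[(a-\eps)_+]\le21(K+1)[c]\le1323(k+1)[c].
\]
Hence $A$ is $1322$-almost divisible.
\end{proof}

The constants have now disappeared, so we can iterate.

\begin{thm}\label{thm:findim}
Let $X$ be a compact metrisable space of finite covering dimension. Every $C(X)$-algebra with pure fibres is pure.
\end{thm}
\begin{proof}
The space $X$ embeds in a cube, and we may extend the algebra by zero fibres. So assume that $X=[0,1]^d$, and use induction on $d$. Through the last coordinate, the algebra is a $C([0,1])$-algebra. Its fibres are the restrictions to the slices $[0,1]^{d-1}\times\{t\}$, which are pure by the inductive hypothesis. Now apply Proposition~\ref{prop:interval}.
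\end{proof}

A $C(X)$-algebra $A$ is \emph{locally trivial} if each $x\in X$ has a closed neighbourhood $Y$ with $A_Y\cong C(Y,A_x)$ as $C(Y)$-algebras. For these algebras, the dimension of the base is irrelevant.

\begin{thm}\label{thm:loctriv}
Let $X$ be any compact Hausdorff space. A locally trivial $C(X)$-algebra with pure fibres is pure. In particular, $C(X,A)$ is pure whenever $A$ is.
\end{thm}
\begin{proof}
Let $A$ be pure. For a finite set $F\subseteq C(X,\R)$, let $X_F$ be the image of $X$ in $\R^F$. The subalgebras $C(X_F,A)$ of $C(X,A)$ are pure by Theorem~\ref{thm:findim}. They form a directed family with dense union, so $C(X,A)$ is pure by Theorem~\ref{thm:known}(a).

In general, cover $X$ by closed sets $Y_1,\dots,Y_m$ over which the algebra is trivial. The kernels of the restrictions to $Y_1\cup\dots\cup Y_i$ form a finite composition series, whose $i$-th subquotient is an ideal in the restriction to $Y_i$. Apply Theorem~\ref{thm:known}(a) again.
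\end{proof}

\section{The Stiefel Bundle}

This section contains the proof of the main result. We first show that the Stiefel spaces of a pure C$^*$-algebra are connected, and then use Section~3 to see that they are contractible.

Let $M(A)$ denote the multiplier algebra of $A$. We call a projection $q\in M(A)$ \emph{full} if $qAq$ generates $A$ as a closed ideal.

\begin{dfn}
For a projection $r\in M(A)$, set
\[
V(A,r)=\{s\in M(A): s^*s=r,\ s-r\in A\},
\]
with the norm topology. The \emph{Stiefel space} $V_f(A,r)$ consists of those $s\in V(A,r)$ for which $1-ss^*$ is full.
\end{dfn}

The group $U(A)$ acts on both spaces by left multiplication. The next lemma shows that the orbits of $U_0(A)$ are open, and hence are the path components of $V(A,r)$.

\begin{lem}\label{lem:close}
If $s,s'\in V(A,r)$ and $\|s-s'\|<\frac12$, then there is $u\in U_0(A)$, depending continuously on $(s,s')$, such that $us=s'$.
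\end{lem}
\begin{proof}
Let $y=s's^*+(1-s's'^*)(1-ss^*)$. Then
\[
y-1=(s'-s)s^*-s'(s'-s)^*(1-ss^*)
\]
lies in $A$ and has norm less than $1$. Since $ys=s'$ and $y^*s'=s$, we may take $u=y|y|^{-1}$.
\end{proof}

For the next three lemmas, fix an orbit $\Omega\subseteq V(A,r)$ of $U_0(A)$, and put $q=1-r$. We call $a\in(rAr)_+$ a \emph{support} of $\Omega$ if $s-r\in\overline{Aa}$ for some $s\in\Omega$. We shall shrink supports until they can be removed altogether.

\begin{lem}\label{lem:perturb}
Let $s\in\Omega$ and $a\in(rAr)_+$. If the distance from $s-r$ to $\overline{Aa}$ is less than $\frac1{100}$, then $a$ is a support. In particular, if $a$ is a support, then so is $(a-\eps)_+$ for all small $\eps>0$.
\end{lem}
\begin{proof}
Choose $g=g_\eps(a)$ with $\|(s-r)(1-g)\|<\frac1{100}$. The identity
\[
(s^*-r)(r-g)=s^*(r-s)(r-g)
\]
shows that $\|(r-g)(s-r)\|<\frac1{100}$ as well. Thus $y=r+(q+g)(s-r)g$ satisfies $\|y-s\|<\frac1{50}$. Moreover, $y-r\in\overline{Aa}$ and $y^*y-r\in\her(a)$. Let $s'=y(y^*y)^{-1/2}$, where the inverse is taken in $rM(A)r$. Then $s'\in V(A,r)$, $s'-r\in\overline{Aa}$ and $\|s'-s\|<\frac1{10}$. By Lemma~\ref{lem:close}, $s'\in\Omega$.
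\end{proof}

Fix also $s_0\in\Omega$ and positive elements $b\in qAq$ and $b'\in(1-s_0s_0^*)A(1-s_0s_0^*)$. For every $s\in\Omega$, the algebra $(1-ss^*)A(1-ss^*)$ contains a unitary conjugate of $b'$.

\begin{lem}\label{lem:remove}
Let $A$ be pure, let $a$ be a support, and let $e\in(rAr)_+$ satisfy $20[e]\le[b]$ and $20[e]\le[b']$. If $g=g_\eps(e)$ for some $\eps>0$, then $(1-g)(a+g)(1-g)$ is a support.
\end{lem}
\begin{proof}
Choose $s\in\Omega$ with $s-r\in\overline{Aa}$. Let $L=\overline{A(a+g)}$, and consider the hereditary subalgebra
\[
B=\{y\in A: ys\in L,\ y^*s\in L\}.
\]
By (C2), $g$ has a $20$-frame $(x_1,\dots,x_{20})$ in $(1-ss^*)A(1-ss^*)$ and a $20$-frame $(y_1,\dots,y_{20})$ in $qAq$. Adding $x_0=sg^{1/2}$ and $y_0=g^{1/2}$, we get two $21$-frames for $g$. They are frames in $B$, because, for $i\geq1$, the elements
\[
x_0^*s=g^{1/2},\qquad x_i^*s=0,\qquad y_0^*s=g^{1/2}(s-r)+g^{1/2},\qquad y_i^*s=y_i^*(s-r)
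\]
all lie in $L$. Proposition~\ref{prop:move} gives $u\in U_0(B)$ with $\|(us-r)g^{1/2}\|<\frac1{100}$. We have $us-r=(u-1)s+(s-r)\in L$. Therefore $us-r$ is at distance less than $\frac1{100}$ from
\[
(us-r)(1-g)\in\overline{A(1-g)(a+g)(1-g)}.
\]
Now apply Lemma~\ref{lem:perturb}.
\end{proof}

\begin{lem}\label{lem:finish}
Let $A$ be pure. If there is a support $a$ with $21[a]\le[b]$ and $21[a]\le[b']$, then $r\in\Omega$.
\end{lem}
\begin{proof}
Choose $\eps>0$ and $s\in\Omega$ with $s-r\in\overline{A(a-\eps)_+}$. Set $g=g_\eps(a)$ and $c=(r-g)^{1/2}$. Since $(a-\eps)_+c=0$, we have $sc=c$. By (C2), $g$ has a $21$-frame $(x_i)$ in $(1-ss^*)A(1-ss^*)$ and a $21$-frame $(y_i)$ in $qAq$. For $t\in[0,1]$, the formulas
\[
s(r-t^2g)^{1/2}+tx_0,\qquad(r-t^2g)^{1/2}+ty_0
\]
define paths in $V(A,r)$ from $s$ to $c+x_0$ and from $r$ to $c+y_0$.

We have $x_i^*c=x_i^*sc=0$ and $y_i^*c=0$. So both frames lie in the hereditary subalgebra $B=\{y\in A: yc=y^*c=0\}$. By Proposition~\ref{prop:move}, there is $u\in U_0(B)$ with $\|ux_0-y_0\|<\frac12$. As $u(c+x_0)=c+ux_0$, Lemma~\ref{lem:close} shows that $c+x_0$ and $c+y_0$ lie in the same orbit.
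\end{proof}

\begin{prop}\label{prop:connected}
Let $A$ be pure, and let $r\in M(A)$ be a projection such that $1-r$ is full. Then $V_f(A,r)=U_0(A)r$.
\end{prop}
\begin{proof}
Clearly $U_0(A)r\subseteq V_f(A,r)$. Let $s_0\in V_f(A,r)$, and let $\Omega$ be its orbit. The element $(s_0-r)^*(s_0-r)$ is a support. By Lemma~\ref{lem:perturb}, so is some cut-down $a_0$ of it. Since $1-r$ and $1-s_0s_0^*$ are full, we can choose $b$ and $b'$ as above and $M\geq1$ such that $[a_0]\le M[b]$ and $[a_0]\le M[b']$. Set
\[
K=20(M+1),\qquad\alpha=K(K+2),\qquad\beta=K(K+1)+1,
\]
and note that $\beta<\alpha$. We claim that, for every support $a$ with $[a]\le[a_0]$, there is a support $\tilde a\in\her(a)$ with $\alpha[\tilde a]\le\beta[a]$.

Choose $\eps>0$ such that $a'=(a-\eps)_+$ is a support. By almost divisibility and (C2), there are $e\in\her(a)_+$ and $\delta>0$ such that $e'=(e-\delta)_+$ satisfies
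\begin{equation}\label{eq:divide}
K[e]\le[a],\qquad[a']\le(K+1)[e'].
\end{equation}
Then $(M+1)20[e]\le M[b]$, so $20[e]\le[b]$. Similarly, $20[e]\le[b']$. Let $g=g_\delta(e)$. By Lemma~\ref{lem:remove},
\[
\tilde a=(1-g)(a'+g)(1-g)\in\her(a)
\]
is a support. Since $\tilde ae'=0$, we have $[\tilde a]+[e']\le[a]$. We also have $[\tilde a]\le[a']+[e]$. Using \eqref{eq:divide}, we obtain
\[
(K+2)[\tilde a]\le(K+1)[\tilde a]+(K+1)[e']+[e]\le(K+1)[a]+[e].
\]
Multiplying by $K$ and using \eqref{eq:divide} once more proves the claim.

Iterating, we find supports $a_n$ with $\alpha^n[a_n]\le\beta^n[a_0]\le\beta^nM[b]$. Choose $n$ with $\alpha^n\ge21(\beta^nM+1)$. Almost unperforation gives $21[a_n]\le[b]$, and in the same way $21[a_n]\le[b']$. By Lemma~\ref{lem:finish}, $r\in\Omega$.
\end{proof}

Applied to a trivial bundle, this connectedness becomes contractibility.

\begin{thm}\label{thm:contractible}
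Let $A$ be pure, and let $r\in M(A)$ be a projection such that $1-r$ is full. Then $V_f(A,r)$ is contractible.
\end{thm}
\begin{proof}
Let $X$ be a compact Hausdorff space and $f\colon X\to V_f(A,r)$ a continuous map. Regard $r$ as a constant multiplier of $C(X,A)$, so that $f\in V(C(X,A),r)$. The projections $1-r$ and $1-ff^*$ are full at each point of $X$. A partition of unity shows that they are full for $C(X,A)$. This algebra is pure by Theorem~\ref{thm:loctriv}, so Proposition~\ref{prop:connected} gives $u\in U_0(C(X,A))$ with $f=ur$. A path from $u$ to $1$ is then a null-homotopy of $f$ in $V_f(A,r)$. Thus $V_f(A,r)$ is weakly contractible.

The map $y\mapsto y(y^*y)^{-1/2}$ retracts an open subset of the affine Banach space $r+Ar$ onto $V(A,r)$. By Lemma~\ref{lem:close}, $V_f(A,r)$ is open in $V(A,r)$. It is therefore an absolute neighbourhood retract, and such a space is contractible if it is weakly contractible \cite{Pa66}.
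\end{proof}

\begin{cor}\label{cor:corner}
Let $A$ be pure and let $q\in M(A)$ be a full projection. Then the inclusion $U(qAq)\to U(A)$ is a homotopy equivalence.
\end{cor}
\begin{proof}
Put $r=1-q$. The map $U(A)\to V_f(A,r)$, $u\mapsto ur$, is surjective by Proposition~\ref{prop:connected} and has local sections by Lemma~\ref{lem:close}. The stabiliser of $r$ is $U(qAq)$. Hence this map is a principal $U(qAq)$-bundle. Its base is metrisable and contractible, so the bundle is trivial \cite[Chapter 4]{Hu94}. Thus $U(A)\cong V_f(A,r)\times U(qAq)$, with $U(qAq)$ included as the fibre over $r$.
\end{proof}

Taking the pure C$^*$-algebra $M_{n+1}(A)$ and $q=1_n\oplus0$, we arrive at our main theorem.

\begin{thm}\label{thm:main}
Every pure C$^*$-algebra $A$ is $K$-stable. More precisely, the inclusion $U(M_n(A))\to U(M_{n+1}(A))$ is a homotopy equivalence for every $n\ge1$.
\end{thm}

By Bott periodicity, $\pi_k(U(A))\cong K_{k+1}(A)$ for all $k\geq0$, with indices taken modulo $2$. In particular, pure C$^*$-algebras are $K_1$-injective and $K_1$-surjective. The same method settles the corresponding question for $K_0$.

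\begin{cor}\label{cor:cancel}
Let $A$ be pure. Two full projections $p,q\in A\otimes\K$ with the same class in $K_0(A)$ are Murray--von Neumann equivalent.
\end{cor}
\begin{proof}
Since $A\otimes\K$ has a full projection, $K_0(A)$ is the Grothendieck group of its semigroup of projections. Hence there are a projection $r\in A\otimes\K$, which we may take orthogonal to $p$ and to $q$, and a partial isometry $v$ with $v^*v=p+r$ and $vv^*=q+r$. Let $D=(q+r)(A\otimes\K)(q+r)$ and $s=vr\in V(D,r)$. The projections $1_D-r=q$ and $1_D-ss^*=vpv^*$ are full in $D$. By Proposition~\ref{prop:connected}, $s=ur$ for a unitary $u\in D$, and so $vpv^*=uqu^*$.
\end{proof}

Combining this with Theorem~\ref{thm:loctriv} gives a counterpart of the triviality theorem of \cite{EP16}.

\begin{cor}
Let $A$ be a unital pure C$^*$-algebra, $X$ a compact Hausdorff space and $n\geq1$. Two locally trivial bundles of Hilbert $A$-modules over $X$ with fibre $A^n$ are isomorphic if and only if they have the same class in $K_0(C(X,A))$.
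\end{cor}
\begin{proof}
The module of sections of such a bundle is given by a projection in $C(X,A)\otimes\K$ that is equivalent to $1_n$ at every point, and is therefore full. Apply Corollary~\ref{cor:cancel} to the pure C$^*$-algebra $C(X,A)$.
\end{proof}

\section{A Non-Pure Bundle with Pure Fibres}\label{sec:example}

In this section we show that Theorems~\ref{thm:findim} and~\ref{thm:loctriv} have no common extension to all bundles over all base spaces. The example is a variant of those of Hirshberg, R{\o}rdam and Winter \cite[Section 4]{HRW07} and uses the Euler class obstruction of Villadsen \cite{Vi98}. We include it for completeness.

Let $X_1=\C P^2$ and $X_n=\C P^{2^{n-1}}$ for $n\ge2$. Let $L_n$ be the hyperplane bundle over $X_n$, and write $\theta$ for the trivial line bundle. Let $A_1$ be the algebra of endomorphisms of $\theta\oplus L_1\oplus L_1$. For $n\ge2$, let $A_n$ be the algebra of endomorphisms of $\theta\oplus L_n$. Then $A=\bigotimes_nA_n$ is a $C(X)$-algebra over $X=\prod_nX_n$. All its fibres are isomorphic to the pure C$^*$-algebra $M_3\otimes M_{2^\infty}$.

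\begin{prop}
The C$^*$-algebra $A$ is not pure.
\end{prop}
\begin{proof}
Let $e,f\in A_1$ be the projections onto $\theta$ and $L_1\oplus L_1$. A complex vector bundle of rank $6$ over $\C P^2$ has a trivial summand of rank $4$, so $4[e]\le3[f]$. If $A$ were pure, then $e$ would be subequivalent to $f$ in $A$, and hence in $A_1\otimes\dots\otimes A_m$ for some $m$. The bundle $W=\bigotimes_{n=2}^m(\theta\oplus L_n)$ would then embed in $(L_1\oplus L_1)\otimes W$. Since $W$ has a trivial summand, the Euler class of $(L_1\oplus L_1)\otimes W$ would vanish.

With $x_n=c_1(L_n)$, this Euler class is
\[
\prod_{F\subseteq\{2,\dots,m\}}\Big(x_1+\sum_{n\in F}x_n\Big)^2 .
\]
Choosing the variable of largest index in each factor gives $x_1^2\prod_{n=2}^mx_n^{2^{n-1}}$, which generates the top cohomology of $X_1\times\dots\times X_m$. All coefficients in the expansion are non-negative, so the Euler class is non-zero. This is a contradiction.
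\end{proof}

\begin{rem}
In Theorem~\ref{thm:main}, almost unperforation alone is not enough, as the example $A=\C$ shows. Nor can pureness be replaced by simplicity \cite{To26} or by proper infiniteness of the unit \cite{PI26}: in both cases $K_1$-injectivity can fail.
\end{rem}

\end{document}
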